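\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newenvironment{proof}{\par\noindent\textsc{Proof-} }{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ha}{\textup{(H1)}}
\newcommand{\Hb}{\textup{(H2)}}

\begin{document}

\title{Constructive exact controllability of semilinear 1D wave equations beyond logarithmic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
M\"unch and Tr\'elat constructed a sequence converging super-linearly to an exact control for $y_{tt}-y_{xx}+g(y)=f1_\omega$ when $g'$ is uniformly H\"older continuous and grows at most like $\beta\log^2|s|$, with $\beta$ small. Much beyond the growth $|s|\log^2|s|$ for $g$, even the existence of a control in a time independent of the data has remained open, in particular for $g(s)=s^3$. We prove exact controllability, for all finite energy data and in the sharp time of the linear equation, for a class which contains every odd defocusing $C^1$ nonlinearity of subexponential growth and every polynomial of odd degree with positive leading coefficient. The control sends a short oscillating pulse of large amplitude, inside which the averaged equation is almost linear. It is the limit of a least-squares sequence, whose order of convergence is $1+r$ when $g'$ is locally H\"older continuous with exponent $r$. In the logarithmic range, the construction requires neither a smallness condition nor a growth condition on $g'$.
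\end{abstract}

\section{Introduction}

We work on $\Omega:=(0,1)$, with a control region $\omega:=(l_1,l_2)$, $0\le l_1<l_2\le 1$. For $T>0$, we write $Q_T:=\Omega\times(0,T)$, $q_T:=\omega\times(0,T)$ and $\Sigma_T:=\partial\Omega\times(0,T)$. Given $g\in C^1(\R)$, with primitive $G(s):=\int_0^s g$, the system under study is
\begin{equation}\label{wave}
\left\{
\begin{aligned}
& y_{tt}-y_{xx}+g(y)=f1_\omega && \textrm{in } Q_T,\\
& y=0 && \textrm{on } \Sigma_T,\\
& (y(\cdot,0),y_t(\cdot,0))=(u_0,u_1) && \textrm{in } \Omega,
\end{aligned}
\right.
\end{equation}
with $(u_0,u_1)\in\boldsymbol V:=H^1_0(\Omega)\times L^2(\Omega)$ and $f\in L^2(q_T)$. Given a target $(z_0,z_1)\in \boldsymbol V$, we call $(y,f)$ a \emph{controlled pair} if it solves \eqref{wave} and $(y(\cdot,T),y_t(\cdot,T))=(z_0,z_1)$. The system is \emph{exactly controllable in time $T$} if such a pair exists for all data and targets in $\boldsymbol V$.

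Zuazua \cite{Z93} proved exact controllability in every time
\begin{equation}\label{time}
T>2\max(l_1,1-l_2)
\end{equation}
when $\limsup_{|s|\to\infty}|g(s)|/(|s|\log^2|s|)$ is small. He also showed that blow-up rules it out if $g(s)\sim -s\log^p|s|$ with $p>2$. Cannarsa, Komornik and Loreti \cite{CKL99,CKL02} replaced the growth condition by a bound on $|G|$ involving iterated logarithms. The approximation of controls was addressed by M\"unch and Tr\'elat in \cite{MT20}. We quote their result in the stronger form that they obtained in \cite{MT22}.

\begin{theorem}\label{thMT}\cite{MT20,MT22}
Assume \eqref{time} and that $g'$ is uniformly H\"older continuous on $\R$ with exponent $r\in(0,1]$. There exists $\beta^0>0$ such that, if
\begin{equation}\label{growthMT}
|g'(s)|\le \alpha+\beta\log^2(1+|s|)\qquad\forall s\in\R
\end{equation}
for some $\alpha\ge0$ and $\beta\in[0,\beta^0)$, then a least-squares sequence converges strongly to a controlled pair from any initial element, with order $1+r$ after finitely many iterations.
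\end{theorem}

Later constructive results deal with several space dimensions \cite{LM,CLM} or with Neumann controls \cite{Cl}. They all keep a condition of type \eqref{growthMT}, with $\beta$ small and a power of the logarithm at most $2$.

For a defocusing nonlinearity such as $g(s)=|s|^{p-1}s$, $p>1$, solutions do not blow up, and the counterexample of \cite{Z93} does not apply. Stabilization followed by a local argument then gives controllability in a time which depends on the size of the data; see Dehman, Lebeau and Zuazua \cite{DLZ} and Joly and Laurent \cite{JL}. Dehman and Lebeau \cite{DL} reached the linear control time for data whose low frequencies are small, and Coron and Tr\'elat \cite{CT} connected steady states in large time. Whether one control time serves for all data is a long-standing question (see the problems collected by Zhang and Zuazua \cite{ZZ}). To our knowledge, it was not settled for any $p>1$, even in one dimension.

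Our purpose is to answer this question for \eqref{wave} and to extend the conclusion of Theorem \ref{thMT} accordingly. We call \emph{Osgood weight} a continuous nondecreasing function $\Lambda:[0,\infty)\to[1,\infty)$ such that $\Lambda(s)=O(\sqrt s)$ at infinity and $\int_1^\infty \frac{ds}{s\Lambda(s)}=\infty$. An example is $C\log(e+s)$. We assume that \emph{one} of the following two conditions holds.

\medskip
\noindent\textbf{(H1)} There is an Osgood weight $\Lambda$ such that $|G(s)|\le(1+s^2)\Lambda(|s|)^2$ for all $s\in\R$.

\medskip
\noindent\textbf{(H2)} For some $C>0$ and for every $\delta>0$,
\begin{align}
& s\,g(s)\ge -C(1+s^2)\log^2(2+|s|) &&\forall s\in\R,\label{sign}\\
& g(s)=O(e^{\delta|s|}) &&\textrm{as } |s|\to\infty,\label{subexp}\\
& g(s)+g(-s)=O\big(1+|g(s)|/s\big) &&\textrm{as } s\to+\infty.\label{odd}
\end{align}

Condition \Ha{} follows from \eqref{growthMT} for any value of $\beta$. It is essentially the setting of \cite{CKL02}, and in this case only the convergence result is new. Condition \Hb{} is the main case. It holds for $|s|^{p-1}s$ with any $p>1$, for $s\log^p(2+s^2)$ with any $p$, for $s\exp((1+s^2)^{a})$ with $a<1/2$, and for every polynomial of odd degree with positive leading coefficient.

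Under \Ha{} or \Hb, we prove in Theorem \ref{main} that \emph{\eqref{wave} is exactly controllable in every time satisfying \eqref{time}}. We also prove that a controlled pair is the limit of a least-squares sequence which converges super-linearly, with order $1+r$ if $g'$ is locally $r$-H\"older continuous.

We solve the equation sidewise, with $x$ as the evolution variable. This device is classical; see Cirin\`a \cite{Ci} and \cite{Z93,CKL02}. The normal derivative at $x=0$ is imposed by the data and the target, except on a short time interval around $T/2$. Exchanging $x$ and $t$ reverses the sign of $g$, so that a defocusing equation becomes focusing and may blow up. We prevent this by placing a large oscillating pulse in the free time interval. Along the characteristics which carry the pulse, $g$ is replaced by an average which is almost affine. A linear approximation problem then allows us to pass from the free solution issued from the data to the free solution ending at the target.

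The use of a large auxiliary trajectory is in the spirit of Coron's return method \cite{Co}. Fast oscillations serve to convexify the dynamics in the method of Agrachev and Sarychev \cite{AS}, and the averaging along characteristics is an elementary form of nonlinear geometric optics \cite{JMR}. The least-squares functional and the descent argument are adapted from \cite{MT20,MT22}, with a different choice of descent direction.

In Section \ref{secLS} we reduce the problem to a Volterra equation and study the least-squares sequence. In Section \ref{secpulse} we construct the pulse and prove the main theorem. Section \ref{seccomments} discusses the sharpness and the limits of the result. Two standard tools, Lemmas \ref{wp} and \ref{volterra}, are proved in the appendix.

From now on, \eqref{time} holds, $g$ satisfies \Ha{} or \Hb, and the data and target are fixed. We write $\Box:=\partial_{tt}-\partial_{xx}$. We denote by $\mathcal H$ the space of pairs $(y,f)$ such that $(y,y_t)\in C([0,T];\boldsymbol V)$, $\Box y\in L^2(Q_T)$ and $f\in L^2(q_T)$, endowed with the sum of these three norms. This norm is equivalent to the one used in \cite{MT20,MT22}. The constant $C$ may change from line to line.

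\section{A sidewise least-squares method and its analysis}\label{secLS}

\subsection{Reduction to a Volterra equation}

Let $\ell:=T/2$. We fix $L$ with $\max(l_1,1-l_2)<L<\ell$ and set $\tau:=(\ell-L)/2$. In the characteristic coordinates
$$
\xi:=\frac{t-x-\ell}{2},\qquad \eta:=\frac{t+x-\ell}{2},
$$
we have $x=\eta-\xi$ and $\Box=\partial_\xi\partial_\eta$. A function keeps the same name in both systems of coordinates. We define
$$
D(a,b):=\{(\xi,\eta):a\le\xi\le\eta\le b\},\qquad D:=D(-\ell,\ell),
$$
$$
Sw(\xi,\eta):=w(\eta)-w(\xi),\qquad K\varphi(\xi,\eta):=\iint_{D(\xi,\eta)}\varphi(\xi',\eta')\,d\xi'd\eta'.
$$
The triangle $D=\{x\ge0,\ x-\ell\le t\le 3\ell-x\}$ contains the rectangle $\{0\le x\le \ell,\ 0\le t\le T\}$.

Let $w\in H^1(-\ell,\ell)$, $\varphi\in L^2(D)$ and $v:=Sw+K\varphi$. Then $v$ is continuous and
\begin{equation}\label{deriv}
v_\eta=w'(\eta)+\int_\xi^\eta\varphi(\xi',\eta)\,d\xi',\qquad
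v_\xi=-w'(\xi)-\int_\xi^\eta\varphi(\xi,\eta')\,d\eta'.
\end{equation}
Hence $\Box v=-\varphi$, and at $x=0$ we have $v=0$ and $v_x=w'((t-\ell)/2)$. By \eqref{deriv}, $|v_\eta|$ is bounded by an $L^2$ function of $\eta$ alone, and $|v_\xi|$ by an $L^2$ function of $\xi$ alone. Therefore
\begin{equation}\label{reg}
\|v\|_{L^\infty(D)}+\|(v,v_t)\|_{C([0,T];H^1(0,\ell)\times L^2(0,\ell))}\le C\big(\|w'\|_{L^2}+\|\varphi\|_{L^2(D)}\big),
\end{equation}
the continuity in time following from the density of smooth $w$ and $\varphi$. We introduce the affine space
$$
\A_w:=\{Sw+K\varphi:\ \varphi\in L^2(D)\},
$$
which is complete for the distance $\|\Box(v-\tilde v)\|_{L^2(D)}$.

We extend the data and the target by zero to $(0,T+1)$. Each of \Ha{} and \eqref{sign} implies $G(s)\ge-(1+s^2)\Lambda(|s|)^2$ for some Osgood weight. By Lemma \ref{wp} and time reversal, the Dirichlet problem for $\Box y+g(y)=0$ on $(0,T+1)\times\R$ has a solution $y^-$ with state $(u_0,u_1)$ at $t=0$, and a solution $y^+$ with state $(z_0,z_1)$ at $t=T$.

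On the strip $0\le\eta-\xi\le T+1$, the functions $y^\pm-Kg(y^\pm)$ are continuous and locally $H^1$. They are annihilated by $\partial_\xi\partial_\eta$ and vanish for $\xi=\eta$. Consequently, there exist $w^\pm\in H^1_{loc}(\R)$ such that
\begin{equation}\label{free}
y^\pm=Sw^\pm+Kg(y^\pm),\qquad w^\pm(0)=0.
\end{equation}

\begin{defi}
A function $w\in H^1(-\ell,\ell)$ is \emph{admissible} if $w-w^-$ is constant on $[-\ell,-\tau]$ and $w-w^+$ is constant on $[\tau,\ell]$.
\end{defi}

We look for an admissible $w$ for which the equation
\begin{equation}\label{side}
v=Sw+Kg(v)\quad\textrm{in } D
\end{equation}
has a continuous solution. The end point $x=1$ is treated by the same construction, applied to the data and the target composed with $x\mapsto1-x$. The corresponding objects carry a hat.

We choose $\chi,\hat\chi\in C^\infty([0,1])$ with disjoint supports, contained respectively in $[0,L)$ and $(1-L,1]$, such that $\chi=1$ on $[0,l_1]$ and $\hat\chi=1$ on $[l_2,1]$. We also fix $y^\star$ such that $(y^\star,0)\in\mathcal H$, with states $(u_0,u_1)$ at $t=0$ and $(z_0,z_1)$ at $t=T$. For instance, one may join two free linear waves by a cut-off in time. For $(v,\hat v)\in\A_w\times\A_{\hat w}$, we define $\mathcal G(v,\hat v):=(y,f)$ by
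\begin{equation}\label{glue}
\begin{aligned}
y(x,t)&:=\chi(x)v(x,t)+\hat\chi(x)\hat v(1-x,t)+(1-\chi-\hat\chi)(x)\,y^\star(x,t),\\
f&:=(\Box y+g(y))_{|q_T}.
\end{aligned}
\end{equation}

\begin{lemma}\label{reduction}
The map $\mathcal G:\A_w\times\A_{\hat w}\to\mathcal H$ is Lipschitz continuous on bounded sets. If $w,\hat w$ are admissible and $v,\hat v$ are continuous solutions of the corresponding equations \eqref{side}, then $\mathcal G(v,\hat v)$ is a controlled pair.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{reg}, from $\Box(\chi v)=\chi\Box v-2\chi'v_x-\chi''v$ and from the local Lipschitz continuity of $g$.

For the second one, $v$ and $y^-$ solve the same Volterra equation on $D(-\ell,-\tau)$. They coincide there by Lemma \ref{volterra}(i). Likewise, $v=y^+$ on $D(\tau,\ell)$. These triangles contain $\{0\le x\le L-|t|\}$ and $\{0\le x\le L-|t-T|\}$ respectively. Thus $v$ has the required initial and final states on $(0,L)$. The same holds for $\hat v$, so that $y$ has the required states on $\Omega$. Finally, $\Box y+g(y)$ belongs to $L^2(Q_T)$. It vanishes for $x<l_1$, where $y=v$, and similarly for $x>l_2$. Hence it equals $f1_\omega$.
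\end{proof}

\subsection{A convergent minimizing sequence}

In this subsection, $\gamma\in C^1(\R)$ is any function satisfying \Ha. It will be either $g$ or a truncation of $g$. Given $w\in H^1(-\ell,\ell)$, we set
$$
\rho(v):=\Box v+\gamma(v),\qquad E(v):=\frac12\|\rho(v)\|^2_{L^2(D)},\qquad v\in\A_w .
$$
Every $v\in\A_w$ satisfies $v=Sw+K(\gamma(v)-\rho(v))$. The zeros of $E$ are therefore the continuous solutions of
\begin{equation}\label{sidegamma}
v=Sw+K\gamma(v)\quad\textrm{in } D.
\end{equation}
Prescribing the normal derivative gives the following property, which replaces the growth condition \eqref{growthMT}.

\begin{lemma}\label{coercive}
The sublevel sets of $E$ in $\A_w$ are bounded in $L^\infty(D)$.
\end{lemma}
\begin{proof}
Let $v\in\A_w$. Consider
$$
\tilde v_{xx}-\tilde v_{tt}-\gamma(\tilde v)=-\rho(v)1_D,\qquad x\in(0,T),\quad t\in(-\ell,3\ell),
$$
with $\tilde v=0$ for $t\in\{-\ell,3\ell\}$ and $(\tilde v,\tilde v_x)=(0,w'((t-\ell)/2))$ at $x=0$. Since \Ha{} is a two-sided bound, Lemma \ref{wp} applies to $-\gamma$, with $x$ as time. It bounds $\|\tilde v\|_\infty$ in terms of $w$ and of an upper bound for $E(v)$. The triangle $D$ is the domain of determinacy of the initial segment, so d'Alembert's formula gives $\tilde v=Sw+K(\gamma(\tilde v)-\rho(v))$ in $D$. By Lemma \ref{volterra}(i), $\tilde v=v$ in $D$.
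\end{proof}

Starting from any $v_0\in\A_w$, we define
\begin{equation}\label{algo}
v_{k+1}:=v_k-\lambda_kY_k,\qquad \lambda_k\in\mathop{\mathrm{argmin}}_{\lambda\in[0,1]}E(v_k-\lambda Y_k),
\end{equation}
where $Y_k\in\A_0$ solves
\begin{equation}\label{direction}
\Box Y_k+\gamma'(v_k)Y_k=\rho(v_k)\quad\textrm{in } D,\qquad Y_k=Y_{k,x}=0\quad\textrm{at } x=0.
\end{equation}
This means $Y_k=K(\gamma'(v_k)Y_k-\rho(v_k))$, an equation which has a unique solution by Lemma \ref{volterra}(i).

\begin{prop}\label{LS}
The sequence \eqref{algo} converges in $\A_w$ to the unique continuous solution $v$ of \eqref{sidegamma}. With $e_k:=\sqrt{2E(v_k)}$, there exist $C>0$ and $\vartheta\in(0,1)$ such that, for all $k\in\N$,
\begin{equation}\label{rate}
\|\Box(v_k-v)\|_{L^2(D)}\le Ce_k,\qquad e_{k+1}\le\min\big(\vartheta,\,C\varpi(Ce_k)\big)\,e_k,
\end{equation}
where $\varpi$ is the modulus of continuity of $\gamma'$ on some compact interval.
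\end{prop}
\begin{proof}
The sequence $(e_k)$ is nonincreasing. By Lemma \ref{coercive}, $(v_k)$ and $(\gamma'(v_k))$ are bounded in $L^\infty(D)$. Lemma \ref{volterra}(i) with $\tilde Z=0$, and then \eqref{direction}, give
\begin{equation}\label{estY}
\|Y_k\|_{L^\infty(D)}+\|\Box Y_k\|_{L^2(D)}\le Ce_k .
\end{equation}
Hence the functions $v_k-\lambda Y_k$, $k\in\N$, $\lambda\in[0,1]$, all take their values in one compact interval, on which we define $\varpi$. From
$$
\rho(v_k-\lambda Y_k)=(1-\lambda)\rho(v_k)+\big(\gamma(v_k-\lambda Y_k)-\gamma(v_k)+\lambda\gamma'(v_k)Y_k\big)
$$
we deduce that
$$
e_{k+1}\le\big(1-\lambda+C\lambda\varpi(C\lambda e_k)\big)e_k\qquad\forall\lambda\in[0,1].
$$
Choose $\lambda_*\in(0,1]$ such that $C\varpi(C\lambda_*e_0)\le1/2$. Taking $\lambda=\lambda_*$ and $\lambda=1$, we obtain the second inequality of \eqref{rate} with $\vartheta=1-\lambda_*/2$. By \eqref{estY}, $\sum_{n\ge k}\|\Box Y_n\|_{L^2(D)}\le Ce_k/(1-\vartheta)$. Thus $(v_k)$ converges to some $v\in\A_w$, and the first inequality holds. By \eqref{reg}, $E$ is continuous, so that $E(v)=0$. Uniqueness follows from Lemma \ref{volterra}(i).
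\end{proof}

\section{Nonlinearities beyond logarithmic growth}\label{secpulse}

Under \Ha, Proposition \ref{LS} with $\gamma=g$ solves \eqref{side} for every $w$. Under \Hb, the function $w$ has to be designed.

\subsection{Averages of the nonlinearity}

For $A\ge1$, let $\mu_A(a):=\frac1{2A}e^{-|a|/A}$. Up to a truncation, this probability density will be the distribution of the values of the pulse. In view of \eqref{subexp}, we may define
$$
F_{0,A}:=g,\qquad F_{1,A}:=g*\mu_A,\qquad F_{2,A}:=g*\mu_A*\mu_A .
$$

\begin{lemma}\label{average}
Assume that $g$ satisfies \Hb{} but not \Ha. There exist $\kappa\in\R$ and sequences $A_j\to\infty$, $\varepsilon_j\to0^+$ such that
$$
\varepsilon_jF_{1,A_j}(s)\to s+\kappa,\qquad \varepsilon_j^2F_{2,A_j}(s)\to0\qquad\textrm{in } C^1_{loc}(\R).
$$
\end{lemma}
\begin{proof}
Let $g_o$ and $g_e$ be the odd and even parts of $g$. For $a\ge0$, we have
\begin{equation}\label{parts}
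g_o(a)\ge-C(1+a)\log^2(2+a),\qquad |g_e(a)|\le C\Big(1+\frac{|g_o(a)|}{1+a}\Big).
\end{equation}
The first bound follows from \eqref{sign}. The second follows from \eqref{odd}, after absorbing the term $|g_e(a)|/a$ for large $a$. Since $\mu_A*\mu_A(a)=\frac1{4A}(1+|a|/A)e^{-|a|/A}$, we compute
$$
\begin{aligned}
F_{1,A}(0)&=\frac1A\int_0^\infty g_e\,e^{-a/A}da, &\quad F_{1,A}'(0)&=\frac1{A^2}\int_0^\infty g_o\,e^{-a/A}da=:m(A),\\
F_{2,A}(0)&=\frac1{2A}\int_0^\infty\Big(1+\frac aA\Big)g_e\,e^{-a/A}da, & F_{2,A}'(0)&=\frac1{2A^3}\int_0^\infty a\,g_o\,e^{-a/A}da.
\end{aligned}
$$
We shall compare these quantities with the smooth functions
$$
n(A):=\frac1{A^2}\int_0^\infty|g_o|\,e^{-a/A}da,\qquad h(A):=\frac{n(A)}{\log^2(eA)},\qquad A\ge1 .
$$

\emph{Choice of $A_j$.} We have $\int_0^A|g_o|\le eA^2n(A)$. If $h$ were bounded, \eqref{parts} would give $|G(\pm A)|\le CA^2\log^2(eA)$, and \Ha{} would hold. So $h$ is unbounded.

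For an integer $j>h(1)$, let $B_j$ be the first point at which $h=j$. Let $A_j$ be the first point $A\ge B_j$ at which $Ah'(A)\le h(A)^{3/2}$. Such a point exists: otherwise $(h^{-1/2})'<-1/(2A)$ on $[B_j,\infty)$, which is impossible for a positive function. Since $h$ increases on $[B_j,A_j]$, we have $h(A_j)=\max_{[1,A_j]}h\ge j$. In particular $A_j\to\infty$ and, for $A=A_j$,
\begin{equation}\label{scale}
n(A)=\max_{[1,A]}n\ \ge\ j\log^2(eA),\qquad An'(A)\le n(A)^{3/2}+2n(A).
\end{equation}

\emph{Estimates at $A=A_j$.} The first bound in \eqref{parts} gives $0\le n(A)-m(A)\le C\log^2(eA)$. Hence $m(A_j)/n(A_j)\to1$ and $m(A_j)\to+\infty$. Next,
$$
\frac{e^{-a/A}}{1+a}\le e^{-a}+\frac{e^{-a/A}-e^{-a}}{a}=e^{-a}+\int_1^A\frac{e^{-a/B}}{B^2}\,dB,
$$
so that, by \eqref{scale},
$$
\int_0^\infty\frac{|g_o|}{1+a}\,e^{-a/A}da\le n(1)+\int_1^An(B)\,dB\le An(A).
$$
Together with the second bound in \eqref{parts}, this yields
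$$
|F_{1,A}(0)|+|F_{2,A}(0)|\le C(1+n(A)).
$$
Finally, differentiating $n$ and using \eqref{scale},
$$
2|F_{2,A}'(0)|\le\frac1{A^3}\int_0^\infty a|g_o|\,e^{-a/A}da=An'(A)+2n(A)\le n(A)^{3/2}+4n(A).
$$

\emph{Conclusion.} For large $j$, set $\varepsilon_j:=1/m(A_j)$, so that $\varepsilon_jF_{1,A_j}'(0)=1$. Along a subsequence, $\varepsilon_jF_{1,A_j}(0)$ converges to some $\kappa\in\R$. Moreover $\varepsilon_j^2F_{2,A_j}(0)$ and $\varepsilon_j^2F_{2,A_j}'(0)$ tend to zero. Since $\mu_A-A^2\mu_A''=\delta_0$, we have $F_{i,A}-A^2F_{i,A}''=F_{i-1,A}$ for $i=1,2$. Thus
$$
F_{i,A}(s)=F_{i,A}(0)\cosh\frac sA+F_{i,A}'(0)\,A\sinh\frac sA-\frac1A\int_0^s\sinh\Big(\frac{s-\sigma}{A}\Big)F_{i-1,A}(\sigma)\,d\sigma .
$$
We take $A=A_j$, multiply this identity and its derivative by $\varepsilon_j^i$, and let $j\to\infty$, first for $i=1$ and then for $i=2$.
\end{proof}

\subsection{The limit problem}

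We shall use the entire function $\I(\zeta):=\sum_{k\ge0}\zeta^k/(k!)^2$. It satisfies $|\I(\zeta)|\le e^{2\sqrt{|\zeta|}}$ on $\mathbb C$. For $\zeta\ge0$, $\I(-\zeta)$ is the Bessel function $J_0(2\sqrt\zeta)$, so that $|\I(-\zeta)|\le1$. Termwise integration gives
\begin{equation}\label{riemann}
\I(\sigma s)=1+\int_0^\sigma\!\!\int_0^s\I(\sigma's')\,ds'd\sigma' .
\end{equation}
Let $\mathcal P$ be the space of real polynomials vanishing at $0$. For $b\in\mathcal P$ and $\sigma\in[0,\ell]$, we set
$$
P_1b(\sigma):=\int_0^1b'(s)\,\I(\sigma(1-s))\,ds,\qquad P_2b(\sigma):=\int_0^1b'(s)\,\I(\sigma s)\,ds .
$$
These functions will describe the effect of the pulse before and after its reflection at $x=0$. The next lemma shows that the two effects can be prescribed simultaneously, up to an arbitrarily small error.

\begin{lemma}\label{dense}
The pairs $(P_1b,P_2b)$, $b\in\mathcal P$, are dense for the uniform norm in
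$$
\mathcal C:=\{(\psi_1,\psi_2)\in C([0,\ell])^2:\ \psi_1(0)=\psi_2(0)\}.
$$
\end{lemma}
\begin{proof}
These pairs form a subspace of $\mathcal C$. Let $(\nu_1,\nu_2)$ be a pair of finite signed measures on $[0,\ell]$ which annihilates it. The functions
$$
h_i(s):=\int\I(\sigma s)\,d\nu_i(\sigma),\qquad i=1,2,
$$
are entire, are bounded on $(-\infty,0]$, and satisfy $|h_i(s)|\le Ce^{2\sqrt{\ell|s|}}$. Since $b'$ is an arbitrary polynomial, $h_1(1-s)+h_2(s)=0$ on $[0,1]$, hence on $\mathbb C$. It follows that $h_2$ is also bounded on $[1,\infty)$, and so on $\R$.

The order of $h_2$ is less than $1$. By the Phragm\'en--Lindel\"of theorem, $h_2$ is bounded in the upper and lower half-planes. It is therefore a constant $c$, and $h_1=-c$. Thus $\int\sigma^kd\nu_i=0$ for all $k\ge1$, and the Weierstrass theorem gives $\nu_2=-\nu_1=c\,\delta_0$. This pair annihilates $\mathcal C$, and we conclude by the Hahn--Banach theorem.
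\end{proof}

The pulse will occupy an interval $[0,\varepsilon]$, which we stretch to $[0,1]$. We thus work on $D^*:=D(-\ell,\ell+1)$ and set
$$
\iota(\xi,\eta):=1_{[0,1]}(\xi)+1_{[0,1]}(\eta)\in\{0,1,2\}.
$$
For $\kappa\in\R$, $b\in\mathcal P$ and $\varepsilon\ge0$, we define
$$
\Phi^*(\xi,\eta,s):=\begin{cases}g(s)&\textrm{if }\iota(\xi,\eta)=0,\\ s+\kappa&\textrm{if }\iota(\xi,\eta)=1,\\ 0&\textrm{if }\iota(\xi,\eta)=2,\end{cases}
$$
and the continuous function
$$
W_{b,\varepsilon}(\xi):=\begin{cases}w^-(\xi)&\textrm{if }\xi\le0,\\ b(\xi)&\textrm{if }0\le\xi\le1,\\ b(1)+w^+(\varepsilon+\xi-1)-w^+(\varepsilon)&\textrm{if }\xi\ge1.\end{cases}
$$
In the rest of this section, the arguments of $y^\pm$ are the characteristic coordinates.

\begin{prop}\label{limit}
For every $\kappa\in\R$, there exists $b\in\mathcal P$ such that the equation
\begin{equation}\label{eqlimit}
Z=SW_{b,0}+K\Phi^*(\cdot,Z)
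\end{equation}
has a continuous solution on $D^*$.
\end{prop}
\begin{proof}
We split $D^*$ into the triangles $D(-\ell,0)$, $D(0,1)$, $D(1,\ell+1)$ and the rectangles
$$
\Pi_1:=[-\ell,0]\times[0,1],\quad \Pi_2:=[0,1]\times[1,\ell+1],\quad \Pi_3:=[-\ell,0]\times[1,\ell+1].
$$
For $\xi\le\xi_0\le\eta_0\le\eta$, we have almost everywhere
$$
1_{D(\xi,\eta)}-1_{D(\xi_0,\eta)}-1_{D(\xi,\eta_0)}+1_{D(\xi_0,\eta_0)}=1_{[\xi,\xi_0]\times[\eta_0,\eta]},
$$
and the same alternating sum of values of $SW_{b,0}$ is zero. It is therefore enough to solve \eqref{eqlimit} on the three triangles, and then the Goursat problems
\begin{equation}\label{goursat}
Z(\xi,\eta)=Z(\xi_0,\eta)+Z(\xi,\eta_0)-Z(\xi_0,\eta_0)+\int_\xi^{\xi_0}\!\!\int_{\eta_0}^\eta\Phi^*(\cdot,Z)
\end{equation}
successively on $\Pi_1$, $\Pi_2$, $\Pi_3$, with $(\xi_0,\eta_0)=(0,0)$, $(1,1)$, $(0,1)$ respectively. Continuity across the interfaces is contained in \eqref{goursat}.

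\emph{The triangles.} By \eqref{free}, the solution is given on them by $y^-(\xi,\eta)$, by $b(\eta)-b(\xi)$ and by $y^+(\xi-1,\eta-1)$ respectively.

\emph{The rectangles $\Pi_1$ and $\Pi_2$.} For $(\sigma,s)\in[0,\ell]\times[0,1]$, let $Z_1(\sigma,s):=Z(-\sigma,s)$ and $Z_2(\sigma,s):=Z(1-s,1+\sigma)$. Then \eqref{goursat} becomes
$$
Z_i(\sigma,s)=a_i(\sigma)+b_i(s)+\int_0^\sigma\!\!\int_0^s(Z_i+\kappa),\qquad i=1,2,
$$
where
$$
a_1(\sigma)=y^-(-\sigma,0),\quad b_1(s)=b(s),\qquad a_2(\sigma)=y^+(0,\sigma),\quad b_2(s)=b(1)-b(1-s).
$$
These linear equations are uniquely solvable by Lemma \ref{volterra}(i). Let $Z_i^0$ be the solutions for $b=0$. They vanish for $\sigma=0$. By \eqref{riemann},
$$
Z_i(\sigma,s)=Z_i^0(\sigma,s)+\int_0^sb_i'(s')\,\I(\sigma(s-s'))\,ds',
$$
and so $Z_i(\cdot,1)=Z_i^0(\cdot,1)+P_ib$. Both components of the pair
$$
\sigma\mapsto\big(y^-(-\sigma,0)-Z_1^0(\sigma,1),\ y^-(0,\sigma)-Z_2^0(\sigma,1)\big)
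$$
vanish at $\sigma=0$, so this pair belongs to $\mathcal C$. Lemma \ref{dense} provides a sequence $(b^n)$ in $\mathcal P$ for which the corresponding solutions $Z^n$ satisfy, uniformly in $\sigma\in[0,\ell]$,
\begin{equation}\label{match}
Z^n(-\sigma,1)\to y^-(-\sigma,0),\qquad Z^n(0,1+\sigma)\to y^-(0,\sigma).
\end{equation}

\emph{The rectangle $\Pi_3$.} For $b=b^n$, equation \eqref{goursat} reads
$$
Z=\psi_n+\int_\xi^0\!\!\int_1^\eta g(Z),\qquad \psi_n(\xi,\eta):=Z^n(0,\eta)+Z^n(\xi,1)-Z^n(0,1).
$$
It depends on $b^n$ only through $\psi_n$. By \eqref{match}, $\psi_n$ converges uniformly to $y^-(0,\eta-1)+y^-(\xi,0)$. By \eqref{free} and the alternating sum above, the limit equation has the continuous solution $y^-(\xi,\eta-1)$, which is defined on all of $\Pi_3$ since $\eta-1-\xi\le T$ there. Lemma \ref{volterra}(ii) gives a continuous solution on $\Pi_3$ for $n$ large. We take $b=b^n$ for such an $n$.
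\end{proof}

\subsection{Construction of the pulse and main result}

\begin{prop}\label{pulse}
Assume \Hb. There exists an admissible $w$ for which \eqref{side} has a continuous solution on $D$.
\end{prop}
\begin{proof}
If \Ha{} also holds, any admissible $w$ is suitable by Proposition \ref{LS}. Otherwise, let $\kappa$, $A_j$, $\varepsilon_j$ be given by Lemma \ref{average}, and let $b$ be given by Proposition \ref{limit}. We apply Lemma \ref{volterra}(ii) three times. Each parameter is fixed before the next one is chosen.

\emph{Step 1: amplitude and width.} Let $\Phi_j(\xi,\eta,s):=\varepsilon_j^{\,\iota}F_{\iota,A_j}(s)$, where $\iota=\iota(\xi,\eta)$. By Lemma \ref{average}, $\Phi_j\to\Phi^*$ and $\partial_s\Phi_j\to\partial_s\Phi^*$, uniformly for bounded $s$. Moreover $W_{b,\varepsilon_j}\to W_{b,0}$ uniformly on $[-\ell,\ell+1]$. We can therefore fix $j$ such that $\varepsilon_j<\tau$ and such that
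$$
Z=SW_{b,\varepsilon_j}+K\Phi_j(\cdot,Z)
$$
has a continuous solution on $D^*$. We write $A:=A_j$ and $\varepsilon:=\varepsilon_j$.

\emph{Step 2: truncation of the distribution.} For $M\ge A$, consider the even probability density $\mu^M:=(1-e^{-M/A})^{-1}\mu_A1_{[-M,M]}$, and set
$$
F_0^M:=g,\qquad F_1^M:=g*\mu^M,\qquad F_2^M:=g*\mu^M*\mu^M .
$$
The derivative of $\mu^M$ is a measure, and
$$
\mu^M\le2\mu_A,\qquad |(\mu^M)'|\le\tfrac2A\,\mu_A+2\mu_A(M)(\delta_M+\delta_{-M}).
$$
The integrals of $e^{|a|/(2A)}$ against $\mu^M$ and $|(\mu^M)'|$ are thus bounded independently of $M$. Since $|g(s)|\le Ce^{|s|/(2A)}$ by \eqref{subexp}, we obtain
$$
|F_i^M(s)|+|(F_i^M)'(s)|\le Ce^{|s|/(2A)},\qquad i=1,2,
$$
uniformly in $M$. By dominated convergence, $F_i^M\to F_{i,A}$ pointwise as $M\to\infty$. We can therefore fix $M$ such that
$$
Z=SW_{b,\varepsilon}+K\big(\varepsilon^{\iota}F^M_\iota(Z)\big)
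$$
has a continuous solution $Z$ on $D^*$.

We now undo the stretching. Let $X:[-\ell,\ell+1]\to[-\ell,\ell+\varepsilon]$ be the piecewise affine bijection with $X(0)=0$, slope $\varepsilon$ on $[0,1]$ and slope $1$ elsewhere. The Jacobian of $(\xi,\eta)\mapsto(X(\xi),X(\eta))$ is exactly $\varepsilon^\iota$. Hence the functions $\overline Z(\xi,\eta):=Z(X^{-1}(\xi),X^{-1}(\eta))$ and $\overline w:=W_{b,\varepsilon}\circ X^{-1}$ satisfy
\begin{equation}\label{averaged}
\overline Z=S\overline w+K\overline\Phi(\cdot,\overline Z)\quad\textrm{in } D,
\end{equation}
where $\overline\Phi(\xi,\eta,s):=F_i^M(s)$ with $i=1_{[0,\varepsilon]}(\xi)+1_{[0,\varepsilon]}(\eta)$. Moreover $\overline w\in H^1(-\ell,\ell)$, $\overline w=w^-$ on $[-\ell,0]$, and $\overline w-w^+$ is constant on $[\varepsilon,\ell]$.

\emph{Step 3: frequency.} Let $\Theta:[0,1]\to[-M,M]$ be the inverse of the distribution function of $\mu^M$. It is Lipschitz continuous, because $\mu^M$ has a positive lower bound on $[-M,M]$, and $\Theta(1/2)=0$. The function
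$$
\theta(\sigma):=\Theta\big(2\,\mathrm{dist}(\sigma+1/4,\mathbb Z)\big)
$$
is Lipschitz continuous and $1$-periodic, and $\theta(0)=0$. It maps the Lebesgue measure on $[0,1]$ to $\mu^M(a)\,da$. For an integer $N\ge1$, we set
$$
\theta_N(\xi):=\theta(N\xi/\varepsilon)\,1_{[0,\varepsilon]}(\xi),\qquad
\Psi_N(\xi,\eta,s):=g\big(s+\theta_N(\eta)-\theta_N(\xi)\big).
$$
The function $\theta_N$ is Lipschitz continuous on $\R$, and $|\theta_N|\le M$. For $s$ in a bounded set, $\Psi_N$ and $\partial_s\Psi_N$ are thus bounded independently of $N$.

We now use the weak-$*$ convergence of rapidly oscillating periodic functions to their mean, together with the evenness of $\mu^M$. For fixed $s$, the weak-$*$ limit of $\Psi_N(\cdot,s)$ is
$$
\int_0^1\!\!\int_0^1g\big(s+\theta(\sigma)-\theta(\sigma')\big)\,d\sigma d\sigma'=F_2^M(s)
$$
where both coordinates lie in $[0,\varepsilon]$. It is $\int_0^1g(s\pm\theta(\sigma))\,d\sigma=F_1^M(s)$ where exactly one of them does, and it is $g(s)$ elsewhere. So the limit is $\overline\Phi(\cdot,s)$. In view of \eqref{averaged}, for $N$ large there exists $Z_N\in C(D)$ such that
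$$
Z_N=S\overline w+Kg(Z_N+S\theta_N).
$$
Then $v:=Z_N+S\theta_N$ solves \eqref{side} with $w:=\overline w+\theta_N$. This function $w$ is admissible because $\varepsilon<\tau$.
\end{proof}

For $R>0$, let $g_R$ be the $C^1$ function which equals $g$ on $[-R,R]$ and is affine on each of the two remaining half-lines. It satisfies \Ha. We can now state the main result.

\begin{theorem}\label{main}
Let $T>2\max(l_1,1-l_2)$ and let $g\in C^1(\R)$ satisfy \Ha{} or \Hb. Then \eqref{wave} is exactly controllable in time $T$.

More precisely, let $(u_0,u_1),(z_0,z_1)\in\boldsymbol V$.
\begin{itemize}
\item Under \Ha, let $w,\hat w$ be any admissible functions and let $\gamma:=g$.
\item Under \Hb, let $w,\hat w$ be given by Proposition \ref{pulse} and let $\gamma:=g_R$, for any sufficiently large $R$.
\end{itemize}
Let $(v_k)$ and $(\hat v_k)$ be defined by \eqref{algo} from arbitrary elements of $\A_w$ and $\A_{\hat w}$. Then $(y_k,f_k):=\mathcal G(v_k,\hat v_k)$ converges in $\mathcal H$ to a controlled pair $(y,f)$ for \eqref{wave}. With $d_k:=\sqrt{2E(v_k)}+\sqrt{2E(\hat v_k)}$, there exist $C>0$ and numbers $\vartheta_k\in[0,1)$ tending to zero such that
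$$
\|(y_k,f_k)-(y,f)\|_{\mathcal H}\le Cd_k,\qquad d_{k+1}\le\vartheta_kd_k\qquad\forall k\in\N .
$$
If $g'$ is locally H\"older continuous with exponent $r\in(0,1]$, then also $d_{k+1}\le Cd_k^{1+r}$ for all $k\in\N$.
\end{theorem}
\begin{proof}
The equations \eqref{side} associated with $w$ and $\hat w$ have continuous solutions $v$ and $\hat v$. This follows from Proposition \ref{LS} under \Ha, and from Proposition \ref{pulse} under \Hb. By Lemma \ref{reduction}, $(y,f):=\mathcal G(v,\hat v)$ is a controlled pair.

Under \Hb, take any $R\ge\max(\|v\|_\infty,\|\hat v\|_\infty)$. In both cases, $v$ and $\hat v$ then solve \eqref{sidegamma}. By Proposition \ref{LS}, they are the limits of $(v_k)$ and $(\hat v_k)$. We add the estimates \eqref{rate} for the two sequences and use the Lipschitz continuity of $\mathcal G$. This gives the stated bounds with $\vartheta_k=\min(\vartheta,C\varpi(Cd_k))$. If $g'$ is locally $r$-H\"older continuous, so is $\gamma'$, and $\varpi(s)\le Cs^r$.
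\end{proof}

\section{Additional comments}\label{seccomments}

\textbf{1.} For $g(s)=|s|^{p-1}s$ with $p>1$, Theorem \ref{main} gives exact controllability in every time satisfying \eqref{time}, and convergence with order $\min(p,2)$. In the cubic case the pulse can be taken sinusoidal. With $\theta(\sigma)=A\sin(2\pi\sigma)$, the two averages of $g$ are $s^3+\frac32A^2s$ and $s^3+3A^2s$. The conclusion of Lemma \ref{average} holds for them with $\varepsilon=2/(3A^2)$ and $\kappa=0$, and no truncation of the distribution is needed.

\medskip
\noindent\textbf{2.} The threshold in \eqref{time} cannot be lowered. Suppose for instance that $T<2l_1$. By finite speed of propagation, near $(x,t)=(0,T/2)$ a controlled solution coincides both with the free solution issued from $(u_0,u_1)$ and with the free solution ending at $(z_0,z_1)$. These two solutions can be prescribed independently at $t=T/2$, so controllability fails. The exponent $2$ in \eqref{sign} cannot be increased either, since odd nonlinearities behaving like $-s\log^p|s|$, $p>2$, satisfy \eqref{subexp} and \eqref{odd} and fall under the negative result of \cite{Z93}.

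\medskip
\noindent\textbf{3.} Every nonlinearity of Theorem \ref{thMT} satisfies \Ha. So do $s\sin s$, $\sin(s^2)$, and $\beta s\log^2(2+s^2)$ for large $|\beta|$, which that theorem does not cover. Our algorithm is not the one of \cite{MT20,MT22}. There, the descent direction is given by a null control of minimal norm. Here it solves the linear Cauchy problem \eqref{direction}, and the initial and final conditions are in general met only in the limit. We make no claim about the minimal norm iteration under \Ha{} or \Hb.

\medskip
\noindent\textbf{4.} The proof also gives boundary controllability. If $T>2$, take $L\in(1,T/2)$ and let $v$ solve \eqref{side} with $w$ admissible. By \eqref{deriv}, the trace of $v$ on $x=1$ belongs to $H^1(0,T)$. It is a Dirichlet control steering $(u_0,u_1)$ to $(z_0,z_1)$ in time $T$.

\medskip
\noindent\textbf{5.} Under \Hb, the polynomial $b$ solves a linear approximation problem, and $j$, $M$, $N$, $R$ are then taken large enough, in this order. We obtain no explicit bound on these parameters or on the cost of the control. A given choice can be checked a posteriori: for any admissible $w,\hat w$ and any $R$, the sequences \eqref{algo} with $\gamma=g_R$ converge, and their limits yield a controlled pair whenever they are bounded by $R$.

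\medskip
\noindent\textbf{6.} Condition \eqref{subexp} makes the averages of $g$ almost affine. Condition \eqref{odd} keeps $\kappa$ finite; it arises because the pulse changes sign upon reflection. We do not know whether these two conditions are necessary. In particular, the cases $g(s)=\sinh s$ and $g(s)=s^3+|s|^{5/2}$ are not covered, and the argument is restricted to one space dimension.

\section{Appendix: the Cauchy problem and Volterra equations}

The first lemma is a variant of global existence results from \cite{CH,CKL99}.

\begin{lemma}\label{wp}
Let $I$ be a bounded interval and $T_0>0$. Let $\gamma\in C^1(\R)$ satisfy $\int_0^s\gamma\ge-(1+s^2)\Lambda(|s|)^2$ on $\R$ for some Osgood weight $\Lambda$. For all initial data in $H_0^1(I)\times L^2(I)$ and all $B\in L^2(I\times(0,T_0))$, the Dirichlet problem for $\Box y+\gamma(y)=B$ has a unique solution in $C([0,T_0];H^1_0(I))\cap C^1([0,T_0];L^2(I))$. Its $L^\infty$ norm stays bounded when the data and $B$ range over bounded sets.
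\end{lemma}
\begin{proof}
The map $y\mapsto\gamma(y)$ is Lipschitz continuous from bounded sets of $H_0^1(I)$ to $L^2(I)$. Hence there is a unique maximal solution, and it suffices to bound its energy norm. Set
$$
\mathcal E(t):=1+\sup_{t'\le t}\|(y_x,y_t)(t')\|_{L^2(I)},\qquad \zeta(t):=1+\|y(0)\|_{L^2(I)}+\int_0^t\mathcal E .
$$
For $t'\le t$, we have $\|y(t')\|_{L^2}\le\zeta(t)$ and $\|y(t')\|_{L^\infty}\le C\mathcal E(t)$. The energy identity gives
$$
\mathcal E^2\le C\zeta^2\Lambda(C\mathcal E)^2+C\mathcal E,\qquad\textrm{hence}\qquad \mathcal E\le C\zeta\Lambda(C\mathcal E),
$$
with $C$ uniform for bounded data and $B$. Since $\Lambda(s)=O(\sqrt s)$, we first get $\mathcal E\le C\zeta^2$, and then $\zeta'=\mathcal E\le C\zeta\Lambda(C\zeta^2)$. The substitution $s=C\zeta^2$ shows that $\int^\infty\frac{d\zeta}{\zeta\Lambda(C\zeta^2)}=\infty$. Thus $\zeta$ is bounded up to time $T_0$, and so is $\mathcal E$.
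\end{proof}

Now let $\mathcal O$ be either a triangle $D(a,b)$ or a rectangle $[\xi_1,\xi_0]\times[\eta_0,\eta_1]$ with $\xi_0\le\eta_0$. We write $K_{\mathcal O}\varphi:=K(\varphi1_{\mathcal O})$. We say that a family of functions $\Phi:\mathcal O\times\R\to\R$, measurable in $(\xi,\eta)$, is \emph{locally equi-Lipschitz} if for every $R$ they are bounded, and Lipschitz continuous in $s$, on $\mathcal O\times[-R,R]$, with constants depending only on $R$. For such a function $\Phi$ and for $\psi\in C(\mathcal O)$, we consider
\begin{equation}\label{volt}
Z=\psi+K_{\mathcal O}\Phi(\cdot,Z),\qquad Z\in C(\mathcal O).
\end{equation}

\begin{lemma}\label{volterra}
\textup{(i)} Equation \eqref{volt} has at most one solution. If $\Phi$ is globally Lipschitz continuous in $s$ with constant $c>0$, then it has a solution $Z$, and
$$
\|Z-\tilde Z\|_\infty\le C(c,\mathcal O)\,\|\tilde Z-\psi-K_{\mathcal O}\Phi(\cdot,\tilde Z)\|_\infty\qquad\forall\tilde Z\in C(\mathcal O).
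$$

\textup{(ii)} Assume that \eqref{volt} has a solution $Z$. Let $\psi_n\to\psi$ in $C(\mathcal O)$. Let $(\Phi_n)$ be locally equi-Lipschitz, with $\Phi_n(\cdot,s)\rightharpoonup\Phi(\cdot,s)$ weakly-$*$ in $L^\infty(\mathcal O)$ for every $s\in\R$. Then, for $n$ large, the equation $Z_n=\psi_n+K_{\mathcal O}\Phi_n(\cdot,Z_n)$ has a solution in $C(\mathcal O)$, and $Z_n\to Z$ uniformly.
\end{lemma}
\begin{proof}
(i) For $\lambda>0$, we have $K_{\mathcal O}(e^{\lambda(\eta-\xi)})\le\lambda^{-2}e^{\lambda(\eta-\xi)}$. With $\lambda=\sqrt{2c}$, the right-hand side of \eqref{volt} is a contraction of ratio $1/2$ for the norm $\sup_{\mathcal O}e^{-\lambda(\eta-\xi)}|Z|$. This gives existence, uniqueness and the estimate in the globally Lipschitz case. Uniqueness in general follows by truncating $\Phi$ outside the ranges of two given solutions.

(ii) Let $R:=\|Z\|_\infty+1$ and let $\pi_R$ be the projection of $\R$ onto $[-R,R]$. By (i), the equation with datum $\psi_n$ and nonlinearity $\Phi_n(\cdot,\pi_R(s))$ has a solution $Z_n$, and
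$$
\|Z_n-Z\|_\infty\le C\Big(\|\psi_n-\psi\|_\infty+\big\|K_{\mathcal O}\big(\Phi_n(\cdot,Z)-\Phi(\cdot,Z)\big)\big\|_\infty\Big),
$$
with $C$ independent of $n$.

The assumption gives $\Phi_n(\cdot,\tilde Z)\rightharpoonup\Phi(\cdot,\tilde Z)$ weakly-$*$ for every measurable $\tilde Z$ with finitely many values. Since $Z$ is a uniform limit of such functions, the uniform Lipschitz bound extends this convergence to $Z$. Hence $K_{\mathcal O}(\Phi_n(\cdot,Z)-\Phi(\cdot,Z))$ tends to zero pointwise. These functions have a common Lipschitz constant on $\mathcal O$, so the convergence is uniform. Thus $Z_n\to Z$ uniformly. For $n$ large, $\|Z_n\|_\infty\le R$ and the truncation has no effect.
\end{proof}

\end{document}
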